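# Factorization of Local Spectral Statistics for Polynomials in Wigner Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the joint local eigenvalue statistics of arbitrary self-adjoint polynomials $P$, with scalar or matrix coefficients, in independent complex Wigner matrices. The self-similarity of a rooted tree gives an algebraic equation for the limiting resolvent, which is stable at all but finitely many energies $E$. At every such energy, the eigenvalue process converges to a superposition of dilated sine processes attached to factors of $P-E$. Inequivalent factors carry independent processes. Moreover, if $P-E$ is irreducible, the limit is a single sine process as soon as the density of states at $E$ is positive and finite.

## 1 Introduction

A self-adjoint polynomial $P(X_1,\dots,X_k)$ in independent $N\times N$ Wigner matrices is a basic model of a random matrix with strongly dependent entries. With matrix coefficients, polynomials of degree one already give block, or Kronecker, ensembles [AEKN]. The global behaviour of the spectrum is described by free probability [Voi, HT, An]. At the scale of the eigenvalue spacing, one Wigner matrix is governed by the sine process [EY]. This cannot hold for every polynomial, since $X_1^2$ folds two parts of a spectrum onto each other. The problem is to find the limit in general.

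We solve this problem for complex Wigner matrices, outside a finite set of energies defined by an explicit stability condition.

The first part of the answer is algebraic. In Section 2 we show that all but finitely many energies are *regular*, see Definition 2.2. In Section 3 we decompose $P-E$ at a regular energy into elementary pieces, which we call simple pencils. We also prove that every bulk energy at which $P-E$ is irreducible is regular.

The second part is probabilistic. Inequivalent simple pencils produce independent sine processes, although they are evaluated on the same matrices. This is Theorem 4.1. It leads to Theorem 4.2, which gives the joint limit for any finite family of polynomials and regular energies. Corollary 4.3 spells out the irreducible and the scalar cases.

The closest earlier result is due to Guionnet, Huang and Wang [GHW]. They prove bulk universality, in the real and complex cases, at all but finitely many energies for a scalar polynomial that is *noncomposite*, that is, not of the form $f(p)$ with $f$ univariate of degree at least two. In the complex case we remove the noncomposite assumption, allow matrix coefficients and obtain joint laws. We also show that a bulk energy can be exceptional only if $P-E$ factors. Before [GHW], Figalli and Guionnet [FG] treated a perturbative regime. Erdős, Krüger and Nemish [EKN] proved a local law under two stability conditions and asked whether these hold throughout the bulk. Propositions 2.3 and 3.6 and Remark 3.7 answer that question.

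Our starting point is the method of Joye and Marin [JM] for quantum walks. They cut a rooted tree into copies of itself, obtain a polynomial equation for the resolvent at the root, and confine all singular behaviour to a finite set, which they then examine. We do the same for the tree that underlies the large $N$ limit. The resulting equation is well known [Le, HT], as are related algebraicity results [Ao, SS].

Like [GHW], we use a two-resolvent estimate to control eigenvector overlaps, a technique from [CES1]. The use of overlaps to prove universality goes back to [BEYY], and their use to prove independence to [CES2]. Whereas [GHW] conclude with the loop equations of [BH], we show that an *independent* Gaussian matrix can be added to each simple pencil without changing the joint statistics. We then apply [LSY].

Real symmetric matrices and non-regular energies are not treated here.

## 2 Polynomials and the Rooted Tree

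### 2.1 Polynomials and Pencils

Let $X=(X_1,\dots,X_k)$ be independent Hermitian $N\times N$ matrices. In each $\sqrt N X_\alpha$, the entries on and above the diagonal are independent and centered, with finite moments of all orders and laws not depending on $N$. The diagonal entries are identically distributed with variance $1$. The others are identically distributed, with independent real and imaginary parts of variance $1/2$.

Let $P=P^*\in M_d(\mathbb C\langle x_1,\dots,x_k\rangle)$. For $E\in\mathbb R$ we study the point process
$$\mathcal N(P,E)=\sum_a\delta_{N(\lambda_a-E)},$$
where the $\lambda_a$ are the eigenvalues of $P(X)$. Convergence is in law for the vague topology. The sine process $\xi$ is the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$. For real $c\neq0$, its image $\xi/c$ under $x\mapsto x/c$ has intensity $|c|$.

Let $\Omega$ be a $k$-tuple of $N\times N$ matrices of indeterminates. We call a matrix polynomial $f$ *irreducible* if $\det f(\Omega)$ is irreducible for all large $N$, and define *coprime* pairs likewise. A scalar polynomial is irreducible in this sense exactly when it is irreducible in the free algebra [HKV].

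A *pencil* is a matrix polynomial $\Lambda=K_0-\sum_{\alpha=1}^kK_\alpha x_\alpha$. For Hermitian pencils we put $S[R]=\sum_{\alpha\ge1}K_\alpha RK_\alpha$. A *congruence* replaces $\Lambda$ by $g^*\Lambda g$, with $g$ constant and invertible.

Every $P$ has a linearization [An]. This is a Hermitian pencil $L=(L_{\mu\nu})_{\mu,\nu=1,2}$ such that $L_{22}$ has a polynomial inverse and $P=L_{11}-L_{12}L_{22}^{-1}L_{21}$. We fix one, and take $L=P$ if $P$ is a pencil. Let $J$ be the projection on the first block. Then $\det(L(\Omega)-zJ)$ is a nonzero constant multiple of $\det(P(\Omega)-z)$, and
$$(L-zJ)^{-1}=v(P-z)^{-1}v^*+\begin{pmatrix}0&0\\0&L_{22}^{-1}\end{pmatrix},\qquad v=\begin{pmatrix}1\\-L_{22}^{-1}L_{21}\end{pmatrix}.\tag{1}$$

### 2.2 The Rooted Tree

Let $\mathcal T$ be the tree of words in $\{1,\dots,k\}$, rooted at the empty word, in which $w$ is joined to each $\alpha w$. On $\ell^2(\mathcal T)$ put $l_\alpha\delta_w=\delta_{\alpha w}$ and $s_\alpha=l_\alpha+l_\alpha^*$. The $s_\alpha$ are free semicircular variables, and the root defines a trace on the algebra they generate.

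For a self-adjoint matrix polynomial $f$, the spectrum of $f(X)$ lies in any given neighbourhood of that of $f(s)$ with probability tending to one [An]. Apply this to $f^*f$ for a general $f$. With probability tending to one, $\|f(X)\|\le C$, and also $\|f(X)^{-1}\|\le C$ if $f(s)$ is invertible.

For $k$-tuples of square matrices, let $B^*=(B_\alpha^*)$, let $B_w$ be the product along a word $w$, and set
$$\Phi_{B,B'}(R)=\sum_\alpha B_\alpha RB'_\alpha,\qquad r(B)=\lim_{l\to\infty}\Big(\sum_{|w|=l}\|B_w\|^2\Big)^{1/l}.$$
Thus $r(B)$ is the spectral radius of $\Phi_{B,B^*}$. By Cauchy–Schwarz, that of $\Phi_{B,B'}$ is at most $\sqrt{r(B)r(B')}$.

We call an invertible matrix $M$ *stable* if $R\mapsto R-MS[R]M$ is invertible. We always write $A_\alpha=MK_\alpha$. The substitution $R\to RM$ shows that $M$ is stable if and only if $1$ is not an eigenvalue of $\Phi_{A,A}$.

**Lemma 2.1.** *Let $K$ be a matrix such that $K-\sum K_\alpha\otimes s_\alpha$ is invertible, and let $M$ be the block of its inverse at the root. Then*
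$$M^{-1}=K-S[M].\tag{2}$$
*Moreover $r(A)<1$, so $M$ is stable.*

**Proof:** Removing the root leaves the $k$ subtrees $\{w\alpha:w\in\mathcal T\}$. Each carries a copy of the same operator, coupled to the root by $-K_\alpha$. The Schur complement formula gives (2). It also shows that the column of the inverse at the root satisfies $\mathcal G_{w\alpha}=\mathcal G_wK_\alpha M$, so $\mathcal G_w=A_wM$. This column is square summable. Hence $\Phi_{A,A^*}^l\to0$ and $r(A)<1$. ∎

For $\operatorname{Im}z>0$, let $M(z)$ be the root block of $(L(s)-zJ)^{-1}$. By (1) it is analytic, with $\operatorname{Im}M(z)\ge0$. The density of states is
$$\rho_P(E)=\lim_{\eta\downarrow0}\pi^{-1}\operatorname{tr}\big(J\operatorname{Im}M(E+i\eta)\big).$$
The *bulk* is the set where $0<\rho_P<\infty$.

**Definition 2.2.** An energy $E$ is *regular* for $P$ if $M(E)=\lim_{\eta\downarrow0}M(E+i\eta)$ exists and is stable. A Hermitian pencil is *regular* if $0$ is a regular energy for it.

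The limit is automatically invertible, by (2). Regularity is the pointwise form of conditions (M1) and (M2) of [EKN].

**Proposition 2.3.** *The entries of $M(z)$ are algebraic functions, and all but finitely many energies are regular.*

**Proof:** Consider the field generated over $\mathbb C(z)$ by the entries. A derivation $\delta$ of this field over $\mathbb C(z)$, applied to (2), gives $\delta M=MS[\delta M]M$. So $\delta=0$ by Lemma 2.1, and the extension is algebraic.

The entries therefore continue analytically across the real axis outside a finite set. The determinant of $R\mapsto R-MS[R]M$ is a nonzero algebraic function, so it has finitely many zeros. ∎

A *solution* for a Hermitian pencil is a matrix $M$ with $\operatorname{Im}M\ge0$ and $M^{-1}=K_0-S[M]$. A congruence changes $M$ into $g^{-1}M(g^*)^{-1}$ and $A$ into $g^{-1}Ag$. A regular pencil is always equipped with the solution $M(0)$, for which $r(A)\le1$ by continuity.

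**Lemma 2.4.** *i) If $E$ is regular for $P$, every pencil $\Lambda$ congruent to $L-EJ$ is regular, and its solution is the transform of $M(E)$.*

*ii) A Hermitian pencil $\Lambda$ with a stable solution $M$ such that $\operatorname{Im}M>0$ is regular, and $M=M(0)$.*

*In both cases the root block of $(\Lambda(s)-z)^{-1}$ extends analytically to $z=0$.*

**Proof:** By stability and the implicit function theorem, (2) has a locally unique analytic branch of stable solutions for $K$ near $K_0$.

In case i), write $\Lambda=g^*(L-EJ)g$. The operator $\Lambda(s)-i\eta g^*Jg-z$ is invertible if $\eta\ge0$ and $\operatorname{Im}z>0$, and also if $\eta>0$ and $z=0$. The small parameters $(\eta,z)$ of this kind form a connected set. The subset where the root block agrees with the branch is open and closed. It contains $(\eta,0)$ for small $\eta$, so it is everything.

In case ii), the branch keeps a positive definite imaginary part. For $K=K_0-z$ with $\operatorname{Im}z>0$, equation (2) has only one such solution [HRS]. ∎

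## 3 Simple Pencils

The *blocks* of a tuple are the irreducible diagonal blocks of a block triangular form, counted with multiplicity. We write $\sim$ for simultaneous similarity, and set
$$\Lambda_B=1+\sum B_\alpha^2-\sum B_\alpha x_\alpha .$$
The first statement below is familiar from the theory of finitely correlated states [FNW].

**Lemma 3.1.** *i) Let $B,B'$ be irreducible tuples with $r(B),r(B')\le1$. Then $\Phi_{B,B'^*}$ has a nonzero fixed point if and only if $r(B)=1$ and $B\sim B'$. In that case the fixed points form a line.*

*ii) If $r(B)<1$, then $\Lambda_B(s)$ is invertible.*

*iii) Suppose $\det(C_0\otimes 1-\sum C_\alpha\otimes\Omega_\alpha)$ is a nonzero constant, with $N$ at least the size of $C_0$. Then $C_1,\dots,C_k$ have a common nonzero null vector, and so do their adjoints.*

**Proof:** i) By the Perron–Frobenius theorem [EH], $\Phi_{B,B^*}$ has a positive definite eigenvector for the eigenvalue $r(B)$. This proves sufficiency. It also lets us assume $\sum B_\alpha B_\alpha^*=r(B)$, and likewise for $B'$.

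Let $R$ be a fixed point of norm one, and let $U$ be the subspace where $\|Ru\|=\|u\|$. For $u\in U$,
$$\|u\|^2=\sum_\alpha\langle B_\alpha^*Ru,RB_\alpha'^*u\rangle\le\sqrt{r(B)r(B')}\,\|u\|^2 .$$
Equality forces $r(B)=r(B')=1$, $B_\alpha'^*u\in U$ and $B_\alpha^*Ru=RB_\alpha'^*u$. So $U$ is the whole space and $R$ is an intertwiner. Schur's lemma concludes.

ii) We have $\Lambda_B(s)=(1-\sum B_\alpha\otimes l_\alpha^*)(1-\sum B_\alpha\otimes l_\alpha)$, and both sums have spectral radius $\sqrt{r(B)}$.

iii) Taking $\Omega=0$ shows that $C_0$ is invertible. Put $B_\alpha=C_0^{-1}C_\alpha$. Every $\sum B_\alpha\otimes\Omega_\alpha$ is nilpotent. The choice $\Omega_\alpha=\overline{B_\alpha}\oplus0$ shows that $\Phi_{B,B^*}$ is nilpotent. Hence $B_w=0$ for all long words, which gives both claims. ∎

Let $M$ be a solution for a Hermitian pencil $\Lambda$ of size $n$. Put $\Theta=-\operatorname{Im}M^{-1}=S[\operatorname{Im}M]\ge0$. From (2),
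$$M\Lambda=\Lambda_A,\qquad\Lambda M^*=\Lambda_{A^*},\qquad\Phi_{A,A^*}(\operatorname{Im}M)=\operatorname{Im}M,\qquad\Phi_{A^*,A}(\Theta)=\Theta.\tag{3}$$
Let $\mathcal F$ be the space of fixed points of $\Phi_{A,A^*}$. Note that $M$ is stable exactly when no $\Phi_{B,B'}$, with $B,B'$ blocks of $A$, has a nonzero fixed point.

Below, *invariant* means invariant under $A$. By (3), $\operatorname{ran}\operatorname{Im}M$ and $\mathcal Z=\ker\Theta$ are invariant. Set $[u,w]=\langle u,M^{-1}w\rangle$ and $V^\circ=\{u:[u,V]=0\}$. Since $\Theta\geq0$, the equation $[u,u]=0$ implies $u\in\mathcal Z$.

**Lemma 3.2.** *i) If $V\subset\mathcal Z$ is invariant, so is $V^\circ$. The tuple induced on $\mathbb C^n/V^\circ$ is similar to $(A|_V)^*$.*

*ii) If $W$ is invariant, so is $W_0=\{u\in W:[W,u]=0\}$. The forms $\Lambda$ and $M^{-1}$ descend to $W/W_0$. There they define a Hermitian pencil and a solution, whose tuple is the one induced by $A$.*

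*iii) If $M$ is stable and $C\Lambda=\Lambda D$ for constant matrices $C,D$, then $MC=DM$.*

**Proof:** For $w\in\mathcal Z$ we have $M^{-1}w=(M^*)^{-1}w$. Therefore, for all $u$,
$$[u,w]=\overline{[w,u]},\qquad[A_\alpha u,w]=[u,A_\alpha w].$$
This gives i). Since $W_0\subset\mathcal Z$, it also shows that $W_0$ is invariant and that $[W_0,W]=0$. The identity $\Lambda=M^{-1}\Lambda_A$, which is equivalent to (2), then passes to the quotient. This proves ii).

For iii), put $R=MC-DM$. Equation (2) gives $CM^{-1}-M^{-1}D=S[R]$. Hence $R=MS[R]M$, and $R=0$. ∎

**Definition 3.3.** A Hermitian pencil is *simple* if it has a stable solution with $\operatorname{Im}M>0$ and $A$ irreducible. Two simple pencils are *equivalent* if $\Lambda'=\pm g^*\Lambda g$ with $g$ invertible.

By Lemma 2.4, a simple pencil is regular and this solution is unique.

**Lemma 3.4.** *A direct sum of pairwise inequivalent simple pencils $\Lambda_j$ is regular. Its space $\mathcal F$ is spanned by the matrices $\operatorname{Im}M_j$.*

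**Proof:** By Lemmas 2.4 ii) and 3.1 i), it suffices to show that simple pencils with $A'\sim A$ or $A'\sim A^*$ are equivalent. In both cases (3) gives $\Lambda'=h\Lambda g$ with $h,g$ invertible. After a congruence, $\Lambda'=C\Lambda=\Lambda C^*$. Lemma 3.2 iii) gives $MC=C^*M$. So $C^*$ commutes with $A$ and is a scalar, which is real by the same identity. ∎

**Proposition 3.5.** *After a congruence, a regular pencil takes the form*
$$\Lambda=\begin{pmatrix}0&0&\Lambda_{13}\\0&\Lambda_{22}&\Lambda_{23}\\ \Lambda_{31}&\Lambda_{32}&\Lambda_{33}\end{pmatrix},\tag{4}$$
*where blocks may be empty, with the following properties.*

*i) $\Lambda_{31}$ is square and $\Lambda_{31}(s)$ is invertible.*

*ii) $(\Lambda_{22},M_{22})$ is a direct sum of pencils with their solutions. Each summand is either simple, or is invertible at $s$ and has a Hermitian solution. Equivalent simple summands are congruent.*

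*iii) The map $R\mapsto R_{22}$ is injective on $\mathcal F$.*

**Proof:** Let $V$ be a maximal invariant subspace with $[V,V]=0$. Choose a basis adapted to $V\subset V^\circ\subset\mathbb C^n$. Then $A$ is block upper triangular, and both $M^{-1}$ and $\Lambda=M^{-1}\Lambda_A$ have the shape (4).

By Lemma 3.2 i), $A_{33}\sim A_{11}^*$. If a block $B$ of $A_{11}$ had $r(B)=1$, the pair $(B,B^*)$ would contradict stability. Hence $r(A_{11})=r(A_{33})<1$. Since $\Lambda_{31}=(M^{-1})_{31}\Lambda_{A_{11}}$, Lemma 3.1 ii) gives i).

The map $\Phi_{A,A^*}$ is triangular on the nine blocks $R_{\mu\nu}$. All its diagonal parts, except the one for $(2,2)$, have spectral radius less than one. This gives iii).

The matrix $M_{22}=((M^{-1})_{22})^{-1}$ is a stable solution for $\Lambda_{22}$. Let $W$ be a minimal nonzero invariant subspace for this pencil. Maximality of $V$ forces $W_0=0$, so $W$ and $W^\circ$ are complementary. By (3) they are orthogonal for every coefficient of $\Lambda_{22}$. Thus $\Lambda_{22}$ splits after a congruence, and $M_{22}$ splits with it by Lemma 3.2 iii). Iterating, we reach summands with irreducible tuples.

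Consider one summand. If $r(A)<1$, it is invertible at $s$, and $\operatorname{Im}M=0$ by (3). If $r(A)=1$, then $M\ne M^*$, since otherwise $A\sim A^*$ and stability fails. The range of $\operatorname{Im}M$ is invariant, so $\operatorname{Im}M>0$ and the summand is simple.

Finally, the negative of a simple pencil has solution $-M^*$, whose tuple is similar to $A^*$. By stability, the two signs cannot both occur. ∎

### 3.1 The Irreducible Case

We now examine the finite set left by Proposition 2.3.

**Proposition 3.6.** *If $P-E$ is irreducible and $0<\rho_P(E)<\infty$, then $E$ is regular.*

**Proof:** By (1) and the trace property, $\operatorname{tr}\operatorname{Im}M(z)\le\|v(s)\|^2\operatorname{tr}(J\operatorname{Im}M(z))$. Formula (1) also gives $\|M'(z)\|\le\|\operatorname{Im}M(z)\|/\operatorname{Im}z$. Hence $M(E+i\eta)=O(|\log\eta|)$. Being algebraic, it has a finite limit $M$. This is a solution for $\Lambda=L-EJ$, with $\operatorname{Im}M\ne0$ and $r(A)\le1$.

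By (3), $\det\Lambda(\Omega)$ is proportional to the product of the $\det\Lambda_B(\Omega)$ over the blocks of $A$. By Lemma 3.1 iii), each nonzero block contributes a nonconstant factor. So $A$ has exactly one nonzero block $B$, and $\Lambda_B$ is irreducible. By Lemma 3.1 i), it remains to exclude $B\sim B^*$.

Consider the Hermitian pencils with a non-Hermitian solution whose blocks occur among those of $A$, counted with multiplicity. Replace $(\Lambda,M)$ by one of minimal size $n$. By Lemma 3.2 ii), every proper invariant subspace lies in $\mathcal Z$. Hence $\mathbb C^n/\mathcal Z$ carries an irreducible tuple, which is nonzero by the last identity in (3).

If $\mathcal Z\neq0$, then $\mathcal Z^\circ$ is a nonzero proper invariant subspace. It lies in $\mathcal Z$ and satisfies $\mathcal Z^{\circ\circ}=\mathcal Z$. By Lemma 3.2 i) it carries a second nonzero block, which is impossible. So $\mathcal Z=0$, the tuple is $B$, and $\Lambda=M^{-1}\Lambda_B$ is irreducible.

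Suppose $B^*=hBh^{-1}$. By (3), $C\Lambda=\Lambda D$ with $C=hM$ and $D=M^*h$. Let $c$ be an eigenvalue of $D$. Since $\Lambda(\Omega)$ is generically invertible, $\ker(D-c)$ and $\ker(C-c)$ have the same dimension. The pencil maps the first into the second.

If these subspaces were proper, $\Lambda$ would be triangular with two square blocks, one of them of constant nonzero determinant. By Lemma 3.1 iii), the Hermitian matrices $K_1,\dots,K_k$ would have a common null vector. This is impossible because $B$ is irreducible and nonzero. Hence $C=D=c$, and $M=ch^{-1}=M^*$, a contradiction. ∎

**Remark 3.7.** Irreducibility cannot be dropped. For $P=x_1^2-2x_1$ we have $\rho_P(0)=1/2\pi$, but the root $x_1=2$ gives $\rho_P$ a square root singularity at $0$. The density is analytic at regular energies, so $0$ is not regular for any linearization.

## 4 Spectral Analysis

For $\varphi,\varphi'\in\mathbb C^n\otimes\mathbb C^N$, with components $\varphi_i,\varphi_i'\in\mathbb C^n$, define the overlap matrix
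$$O(\varphi,\varphi')=\sum_{i=1}^N\varphi_i\varphi_i'^* .$$
Writing $B$ for $B\otimes1$, we have $\operatorname{tr}(B\,O(\varphi,\varphi'))=\langle\varphi',B\varphi\rangle$. We denote the trace and Hilbert–Schmidt norms by $\|\cdot\|_1$ and $\|\cdot\|_2$.

The probabilistic input is the following result, proved in the Appendix.

**Theorem 4.1.** *i) Let $\Lambda$ be a regular pencil, and let $\Pi$ be the spectral projection of $\Lambda(X)$ on $[-N^{-2/3},N^{-2/3}]$. If $B$ is orthogonal to $\mathcal F$, then $\mathbb E\|\Pi B\Pi\|_2^2\le N^{-1/6+o(1)}$.*

*ii) Let $\Lambda_1,\dots,\Lambda_q$ be pairwise inequivalent simple pencils, and put $\rho_j=\pi^{-1}\operatorname{tr}\operatorname{Im}M_j$. Then $(\mathcal N(\Lambda_j,0))_j$ converges to $(\xi_j/\rho_j)_j$, where the $\xi_j$ are independent sine processes.*

We record a consequence of i). Let $(\mu_a,\psi_a)$ be orthonormal eigenpairs of $\bigoplus\Lambda_j(X)$, with $\psi_a$ in the summand $j(a)$. Put
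$$Q_j=\frac{\operatorname{Im}M_j}{\operatorname{tr}\operatorname{Im}M_j},\qquad O_{ab}=O(\psi_a,\psi_b),\qquad\Delta_{ab}=O_{ab}-\delta_{ab}Q_{j(a)}.$$
The diagonal blocks of $\Delta_{ab}$ have trace zero. By Lemma 3.4, no nonzero element of $\mathcal F$ has this property. So $\|\Delta_{ab}\|\le C\operatorname{dist}(O_{ab},\mathcal F)$. Summing i) over an orthonormal basis of $\mathcal F^\perp$ gives
$$\mathbb E\,\Xi^2\le N^{-1/6+o(1)},\qquad\text{where }\ \Xi^2=\sum_{|\mu_a|,|\mu_b|\le N^{-2/3}}\|\Delta_{ab}\|^2.\tag{5}$$

We can now state the main result.

**Theorem 4.2.** *Let $(P_i)$ be a finite family of self-adjoint matrix polynomials, and let $E_i$ be regular for $P_i$. There are pairwise inequivalent simple pencils $\Lambda_1,\dots,\Lambda_q$ and finite, possibly empty, multisets $C_{ij}\subset\mathbb R\setminus\{0\}$ such that, jointly in $i$,*
$$\mathcal N(P_i,E_i)\longrightarrow\sum_{j=1}^q\ \sum_{c\in C_{ij}}\xi_j/c ,$$
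*where the $\xi_j$ are independent sine processes. These data do not depend on the laws of the entries. Moreover,*
$$\sum_j\sum_{c\in C_{ij}}|c|=\rho_{P_i}(E_i),\qquad\prod_j\det\Lambda_j(\Omega)^{\#C_{ij}}\ \text{ divides }\ \det(P_i(\Omega)-E_i).\tag{6}$$

**Corollary 4.3.** *i) Suppose the $P_i-E_i$ are irreducible and pairwise coprime, and each $E_i$ is in the bulk of $P_i$. Then the $\mathcal N(P_i,E_i)$ converge to independent sine processes of intensities $\rho_{P_i}(E_i)$.*

*ii) Every nonconstant self-adjoint scalar polynomial is of the form $P=f(p)$, with $f$ real and $p$ self-adjoint and noncomposite. For all but finitely many $E$, the process $\mathcal N(P,E)$ converges to a superposition of independent sine processes. There is one for each real root $y$ of $f(y)=E$ with $\rho_p(y)>0$, and its intensity is $\rho_p(y)/|f'(y)|$.*

**Remarks 4.4.**

i) If the top-degree part of a scalar polynomial is irreducible, as for $x_1x_2+x_2x_1$, then $P-E$ is irreducible for every $E$. Sine statistics then hold at every bulk energy.

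ii) Several dilations of one process can occur, as $\operatorname{diag}(x_1,2x_1)$ shows at $E=0$.

iii) Some energies must be excluded. For instance, $X_1^2$ has of order $\sqrt N$ eigenvalues in $[0,1/N]$.

**Proof of Theorem 4.2:** By Lemma 2.4, Proposition 3.5 applies to each $L_i-E_iJ_i$. Let $\Lambda_1,\dots,\Lambda_q$ represent the equivalence classes of all the simple summands that occur. We approximate each $\mathcal N(P_i,E_i)$ in probability by a fixed function of the $\mathcal N(\Lambda_j,0)$. Joint convergence will then follow from Theorem 4.1 ii).

Drop the index $i$, and let $H=\Lambda(X)$ with $\Lambda$ as in (4). We may assume that the simple summands of $\Lambda_{22}$ are $\nu_j$ copies of $\epsilon_j\Lambda_j$, where $\epsilon_j=\pm1$. After the congruence, $J=\iota\iota^*$ and $(P(X)-E)^{-1}=\iota^*H^{-1}\iota$ for a constant matrix $\iota$.

With probability tending to one, $H$, $H_{31}^{-1}$ and the inverses of the non-simple summands are bounded by a constant. Also $H_{22}$ is invertible, since the sine process has no point at $0$. Solving the triangular system gives
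$$H^{-1}=YH_{22}^{-1}Y^*+O(1),\qquad Y=\begin{pmatrix}-H_{31}^{-1}H_{32}\\1\\0\end{pmatrix},\qquad HY=\begin{pmatrix}0\\H_{22}\\0\end{pmatrix}.$$
Let $\psi_{al}$ be $\psi_a$ placed in the $l$-th copy of $\epsilon_{j(a)}\Lambda_{j(a)}$. Put $\varphi_{al}=Y\psi_{al}$ and $u_{al}=\iota^*\varphi_{al}$. For fixed $\ell$ we obtain, in operator norm,
$$\frac1N(P(X)-E)^{-1}=\sum_{|N\mu_a|\le\ell}\ \sum_{l\le\nu_{j(a)}}\frac{u_{al}u_{al}^*}{\epsilon_{j(a)}N\mu_a}+O(\ell^{-1}+N^{-1}).\tag{7}$$
The number of terms is tight.

We compute the Gram matrix of the $u_{al}$. By Proposition 3.5 iii), there is a linear functional $\omega$ with $\operatorname{tr}(JR)=\omega(R_{22})$ for all $R\in\mathcal F$. Since $\|H\varphi_{al}\|\le\ell/N$, we have $\|(1-\Pi)\varphi_{al}\|\le\ell N^{-1/3}$. By Theorem 4.1 i), the distance from $O(\varphi_{al},\varphi_{bl'})$ to $\mathcal F$ therefore tends to zero in probability, uniformly in the indices. The middle block of this matrix is $O(\psi_{al},\psi_{bl'})$. With (5), we get
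$$\langle u_{bl'},u_{al}\rangle=\omega\big(O(\psi_{al},\psi_{bl'})\big)+o(1)=\delta_{ab}(\Gamma_{j(a)})_{l'l}+o(1).$$
Here $(\Gamma_j)_{l'l}$ is the value of $\omega$ on $Q_j$ placed in the block $(l,l')$. The matrix $\Gamma_j$ is deterministic, and it is positive semidefinite as a limit of Gram matrices.

For a diagonal matrix $D$, the nonzero eigenvalues of $UDU^*$ are those of $(U^*U)^{1/2}D(U^*U)^{1/2}$. Apply this and Weyl's inequality to (7). After padding with zeros, the eigenvalues of the left side are the numbers $\gamma/(\epsilon_{j(a)}N\mu_a)$, with $\gamma$ an eigenvalue of $\Gamma_{j(a)}$, up to an error $O(1/\ell)+o(1)$.

For $f\in C_c(\mathbb R)$, the function $y\mapsto f(1/y)$ is uniformly continuous and vanishes near $0$. Letting $N\to\infty$ and then $\ell\to\infty$ proves the convergence, with
$$C_{ij}=\{\epsilon_j\rho_j\gamma:\ \gamma\text{ a nonzero eigenvalue of }\Gamma_j\}.$$
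Since $\operatorname{Im}M\in\mathcal F$,
$$\sum_j\rho_j\operatorname{tr}\Gamma_j=\pi^{-1}\omega(\operatorname{Im}M_{22})=\pi^{-1}\operatorname{tr}(J\operatorname{Im}M)=\rho_P(E).$$
The divisibility in (6) follows from (4) and $\#C_{ij}\le\nu_j$. ∎

**Proof of Corollary 4.3:** i) The energies are regular by Proposition 3.6. By Lemma 3.1 iii), no $\det\Lambda_j(\Omega)$ is a nonzero constant. So (6) leaves exactly one term for each $i$, and different $i$ use different $j$. The law of $\xi$ is invariant under reflection, so signs do not matter.

ii) Write $P=f(p)$ with $p(0)=0$ and $\deg p$ minimal, so that $p$ is noncomposite. The centralizer of $P$ is a polynomial ring in one element [Be], hence equals $\mathbb C[p]$. It contains $p^*$, so $p^*$ is a multiple of $p$. After multiplying by a phase, $p=p^*$ and $f$ is real.

For all but finitely many $y$, the polynomial $p-y$ is irreducible [Vo, Theorem A] and $y$ is regular. Suppose that two such polynomials $p-y$ and $p-y'$, with $y,y'\neq0$, are not coprime. Their determinants are then proportional for infinitely many $N$. Put $\chi_\Omega(u)=\det(1-up(\Omega))$. Evaluating at $\Omega=0$ and padding with zeros gives $\chi_\Omega(1/y)=\chi_\Omega(1/y')$ in every size.

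For large $N$, $\det p(\Omega)$ is nonconstant [HKV]. We can therefore choose two numerical tuples whose polynomials $\chi_\Omega$ have consecutive degrees. These two polynomials generate the field $\mathbb C(u)$, so they fail to separate only finitely many pairs $y\neq y'$.

Thus, for all but finitely many $E$, the real roots $y$ of $f(y)=E$ are simple and regular for $p$, and the $p-y$ are irreducible and pairwise coprime. Apply Theorem 4.2 to the pairs $(p,y)$ as in i), and map the eigenvalues by $f$. ∎

## 5 Appendix: Proof of Theorem 4.1

Let $\Lambda$ be regular. Let $\mathcal W=\sum_\gamma K'_\gamma\otimes W_\gamma$, with fixed Hermitian $K'_\gamma$ and GUE matrices $W_\gamma$ independent of each other and of $X$. All estimates are uniform in $0\le t\le N^{-9/10}$ and concern
$$H=\Lambda(X)+\sqrt t\,\mathcal W=K_0-\mathbf X,\qquad G(z)=(H-z)^{-1}.$$
We view these as $N\times N$ arrays of $n\times n$ blocks, and put $\langle Y\rangle=N^{-1}\sum_iY_{ii}\in M_n(\mathbb C)$. Let $V$ be an independent Gaussian matrix with the covariance of $\mathbf X$. Then $\mathbb E_V\,VYV=S_t[\langle Y\rangle]$, where $S_t=S+O(t)$.

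We write $a\prec b$ if $\mathbb P(|a|>N^\varepsilon b)\le N^{-D}$ for all $\varepsilon,D>0$ and large $N$. All our variables have polynomially bounded moments, so such bounds pass to expectations. Put $\eta=|\operatorname{Im}z|$ and $\Psi=(N\eta)^{-1/2}$.

### 5.1 Local Law

The argument follows the standard scheme of [EKYY, EKN]. We include it because we need it for $t>0$. Fix a large constant $\eta_1\geq10$. By Lemmas 2.1 and 2.4, there is $\delta>0$ such that $M(z)$, $M(z)^{-1}$ and the inverse of the stability map are bounded for $|\operatorname{Re}z|\le\delta$ and $0\le\operatorname{Im}z\le\eta_1$.

**Lemma 5.1.** *Fix $\sigma>0$. In this region, for $\eta\ge N^{-1+\sigma}$,*
$$\max_{i,j}\|G_{ij}-\delta_{ij}M(z)\|\prec\Psi,\qquad\mathbb E\|\langle G\rangle-M(z)\|^2\prec\Psi^4+t^2 .$$

**Proof:** Let $G^{(i)}$ be the resolvent with block row and column $i$ removed, and let $\mathbb E_i$ be the expectation over that row. With $Z_i=-(1-\mathbb E_i)G_{ii}^{-1}$ and $j,l\ne i$,
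$$G_{ii}^{-1}=K_0-z-S_t[\langle G^{(i)}\rangle]-Z_i,\qquad G_{ij}=G_{ii}\sum_{l\neq i}\mathbf X_{il}G^{(i)}_{lj},\qquad G^{(i)}_{jl}=G_{jl}-G_{ji}G_{ii}^{-1}G_{il}.$$
The difference $G-G^{(i)}$ has rank at most $n$, so $\langle G^{(i)}\rangle=\langle G\rangle+O(\Psi^2)$.

Work on the event where the maximum in the statement is at most $N^{-\sigma/4}$. There the blocks of $G^{(i)}$ are bounded. Centered linear and quadratic forms in independent variables with bounded moments are $\prec$ the $\ell^2$ norm of their coefficients [EKYY]. With $GG^*=\operatorname{Im}G/\eta$, this gives $Z_i\prec\Psi$ and $G_{ij}\prec\Psi$ for $i\ne j$.

Put $D=\langle G\rangle-M$. Inverting the first identity,
$$G_{ii}-M=M(S[D]+Z_i)M+O(\|D\|^2)+O_\prec(\Psi^2+t).\tag{8}$$
Averaging over $i$ and using stability gives $D\prec\Psi$. So on this event the maximum is $\prec\Psi\le N^{-\sigma/2}$.

At $\eta=\eta_1$ no event is needed. The bounds on $Z_i$ and $G_{ij}$ follow from $\|G^{(i)}\|\le1/\eta_1$. The identity $G_{ii}-M=G_{ii}(S_t[\langle G^{(i)}\rangle]-S[M]+Z_i)M$ is then a contraction estimate. Since $G$ is $N^2$-Lipschitz in $z$, a union bound over a fine grid carries the first claim down to $\eta=N^{-1+\sigma}$.

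For $i\ne j$, define $Z_i^{(j)}$ from $G^{(j)}$. The third identity gives $Z_i-Z_i^{(j)}\prec\Psi^2$. Since $\mathbb E_iZ_i=\mathbb E_iZ_i^{(j)}=0$ and $Z_j^{(i)}$ does not depend on row $i$,
$$\mathbb E\operatorname{tr}Z_iZ_j^*=\mathbb E\operatorname{tr}(Z_i-Z_i^{(j)})(Z_j-Z_j^{(i)})^*\prec\Psi^4.$$
Thus $\mathbb E\|N^{-1}\sum Z_i\|^2\prec\Psi^4$, and the average of (8) gives the second claim. ∎

The product of $\eta$ and the largest modulus of an entry of $G$ is nondecreasing in $\eta$. Hence all entries are $\prec1+(N\eta)^{-1}$. Also, an interval of length $\ell$ centered in $[-\delta,\delta]$ contains $\prec1+N\ell$ eigenvalues.

The matrix $\mathbf X$ depends linearly on $O(N^2)$ independent real variables $x\prec N^{-1/2}$. For $\eta\ge N^{-11/10}$, a resolvent expansion shows that the bound on the entries persists when one $x$ is moved anywhere between $0$ and its value. If $\partial_x^2f\prec b$ uniformly under such moves, Taylor's formula gives
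$$\mathbb E\,xf=\mathbb Ex^2\;\mathbb E\,\partial_xf+O_\prec(N^{-3/2}b).\tag{9}$$

### 5.2 Overlaps

We prove Theorem 4.1 i) for $H$, uniformly in $t$. Since $\mathcal F^*=\mathcal F$, we may take $B=B^*$. Let $N^{-2/3}\le\eta\le N^{-1/2}$ and $z_1,z_2\in\{\pm i\eta\}$. Put $G_p=G(z_p)$ and $M_p=M(z_p)$, where $M(\bar z)=M(z)^*$. Finally put $T=\langle G_1BG_2\rangle$.

By Cauchy–Schwarz, the entries of $G_1BG_2$ and their first two derivatives are $\prec1/\eta$. So (9) gives
$$\mathbb E\langle\mathbf XG_1BG_2\rangle=\mathbb E\big(S_t[\langle G_1\rangle]T+S_t[T]\langle G_2\rangle\big)+O_\prec(N^{-1/2}\eta^{-1}).$$
Combine this with $G_1=M_1+M_1(\mathbf X-S[M_1])G_1$ and Lemma 5.1. We get
$$\mathbb ET-M_1S[\mathbb ET]M_2\prec e:=1+\frac1{\sqrt N\eta}+\frac{(\mathbb E\|T\|^2)^{1/2}}{N\eta}.$$
Replacing $M_p$ by $M(0)$ or $M(0)^*$ costs $O_\prec(1)$.

If $z_1=z_2$, stability gives $\mathbb ET\prec e$. If $(z_1,z_2)=(i\eta,-i\eta)$, we get $\operatorname{dist}(\mathbb ET,\mathcal F)\prec e$, hence $\operatorname{tr}(B\,\mathbb ET)\prec e$. The remaining choice gives the same trace, by cyclicity. Let $\Pi_\eta$ be the spectral projection of $H$ on $[-\eta,\eta]$. Then
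$$\mathbb E\|\Pi_\eta B\Pi_\eta\|_2^2\le4\eta^2\,\mathbb E\operatorname{Tr}\big[(B\operatorname{Im}G(i\eta))^2\big]\prec N\eta^2+\sqrt N\eta+\eta\max_{z_1,z_2}(\mathbb E\|T\|^2)^{1/2}.\tag{10}$$

At $\eta'=N^{-1/2}$, the bound $T\prec1/\eta'$ shows that the right side is $\prec1$. Now take $\eta=N^{-2/3}$, and split $B$ into $\Pi_{\eta'}B\Pi_{\eta'}$ and the rest. The eigenvalue count gives $\|G_p\|_1\prec N$ and $\|G_p\|_2^2\prec N/\eta$. Therefore
$$\eta\|T\|\prec(N\eta)^{-1/2}\|\Pi_{\eta'}B\Pi_{\eta'}\|_2+\eta/\eta'.$$
A second use of (10) yields $\mathbb E\|\Pi_\eta B\Pi_\eta\|_2^2\prec N^{-1/6}$. ∎

### 5.3 Independent Gaussian Components

Let $\Lambda=\bigoplus\Lambda_j$ be as in Theorem 4.1 ii), with solutions $M_j$. Define
$$R_j=M_j-Q_j\operatorname{tr}M_j,\qquad\kappa_j=\operatorname{tr}(S[Q_j]Q_j),\qquad b_j=\operatorname{tr}(S[R_j]Q_j)-\tfrac12\operatorname{tr}(K_0Q_j).$$
The matrix $R_j$ is Hermitian, so $b_j$ is real. Also $\kappa_j>0$, because $Q_j$ is positive definite on its summand.

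Let $n_j$ be the size of $\Lambda_j$. Take $\mathcal W=\bigoplus\sqrt{\kappa_j}\,\mathcal W_j$, with independent GUE matrices $\mathcal W_j$ of size $n_jN$ and entry variance $1/N$. Expanding in a basis of Hermitian $n_j\times n_j$ matrices shows that $\mathcal W$ has the form allowed above. Hence (5) holds for $H=\bigoplus H_j$. Put $G_j=(H_j-z)^{-1}$ and $m_j=N^{-1}\operatorname{Tr}G_j$.

**Lemma 5.2.** *Let $F(t)=\prod_pm_{j_p}(z_p)$ have a fixed number of factors, where $z_p=b_{j_p}t+w_p/N$, $w_p=O(1)$ and $|\operatorname{Im}w_p|\ge N^{-\varepsilon}$. For small $\varepsilon>0$ and $t_1=N^{-1+\varepsilon}$,*
$$|\mathbb EF(t_1)-\mathbb EF(0)|\le N^{-1/12+C\varepsilon}$$
*for large $N$, where $C$ depends only on the number of factors.*

**Proof:** Write $F_p$ and $F_{pp'}$ for the product with the indicated factors omitted. Put
$$\theta_{pp'}=\delta_{j_pj_{p'}}\kappa_{j_p}N^{-3}\operatorname{Tr}G_{j_p}(z_p)^2G_{j_p}(z_{p'})^2 .$$
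Gaussian integration by parts in $\mathcal W$ gives $\frac d{dt}\mathbb EF=\mathbb E\,\mathcal DF$, where
$$\mathcal DF=\sum_pF_p\,\big(\kappa_{j_p}m_{j_p}(z_p)+b_{j_p}\big)m_{j_p}'(z_p)+\sum_{p<p'}F_{pp'}\theta_{pp'}.$$

Let $\partial_Y$ be the derivative with respect to $\mathbf X$ in the direction $Y$, so that $\partial_YG=GYG$. The third derivatives of $F$ in one variable $x$ are $\prec N^{C\varepsilon}$. Applying (9) to $f=\partial_xF$ and summing over $x$,
$$\mathbb E\,\mathcal LF\prec N^{1/2+C\varepsilon},\qquad\text{where }\ \mathcal LF=\tfrac12\mathbb E_V\partial_V^2F-\tfrac12\partial_{\mathbf X}F.\tag{11}$$
We show that $\mathcal LF$ is close to $\mathcal DF$. Using $\mathbf X=K_0-z-G^{-1}$, we compute
$$\mathcal Lm_j=\operatorname{tr}\big(S_t[\langle G_j\rangle]\langle G_j^2\rangle\big)-\tfrac12\operatorname{tr}\big((K_0-z)\langle G_j^2\rangle\big)+\tfrac12m_j,\tag{12}$$
$$\mathbb E_V\,\partial_Vm_j(z)\,\partial_Vm_{j'}(z')=\frac1{N^3}\sum_{j(a)=j,\ j(b)=j'}\frac{\operatorname{tr}(S_t[O_{ab}]O_{ba})}{(\mu_a-z)^2(\mu_b-z')^2}.\tag{13}$$

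For $z=z_p$, the eigenvalue count gives
$$\sum_a\frac1{|\mu_a-z|}\prec N^{1+\varepsilon},\qquad\sum_a\frac1{|\mu_a-z|^2}\prec N^{2+2\varepsilon},\qquad\sum_{|\mu_a|>N^{-2/3}}\frac1{|\mu_a-z|^2}\prec N^{5/3}.$$
We use $\|\Delta_{ab}\|\le\Xi$ inside the window of (5), and $\|\Delta_{ab}\|\le2$ everywhere. Put $\Xi'=\Xi+N^{-1/12}$. It follows that (13), at $(z_p,z_{p'})$, equals $\theta_{pp'}+O_\prec(N^{1+4\varepsilon}\Xi')$. In the same way,
$$\langle G_j^2\rangle=Q_jm_j'+O_\prec(N^{1+2\varepsilon}\Xi').$$

Next consider
$$\langle G_j(z)\rangle-Q_jm_j(z)=\frac1N\sum_{j(a)=j}\frac{\Delta_{aa}}{\mu_a-z}.$$
Moving $z$ to $iN^{-5/6}$ changes this by $O_\prec(N^\varepsilon\Xi+N^{-1/6})$. At that point it equals $R_j+O_\prec(N^{-1/12})$, by Lemma 5.1. Hence
$$\langle G_j\rangle=R_j+Q_jm_j+O_\prec(N^\varepsilon\Xi').$$

Inserting these expansions in (12) gives $\mathcal Lm_j=(\kappa_jm_j+b_j)m_j'+O_\prec(N^{1+C\varepsilon}\Xi')$. By the product rule, $\mathcal LF-\mathcal DF\prec N^{1+C\varepsilon}\Xi'$. Now (5) and (11) give $\frac d{dt}\mathbb EF\prec N^{11/12+C\varepsilon}$. Integrating up to $t_1$ proves the lemma. ∎

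For $f\in C_c^\infty(\mathbb R)$, convolution with the Poisson kernel of width $y=N^{-\varepsilon}$ changes $f(u)$ by $O(y/(1+u^2))$. Since $\operatorname{Im}m_j(x+i/N)\prec1$ for $|x|\le\delta$,
$$\operatorname{Tr}f(N(H_j-x))=\frac1\pi\int f(u)\operatorname{Im}m_j\Big(x+\frac{u+iy}N\Big)du+O_\prec(N^{-\varepsilon}),$$
and both sides are $\prec1$. By Lemma 5.2, for $\varepsilon$ small enough, the moment
$$\mathbb E\prod_p\operatorname{Tr}f_p\big(N(H_{j_p}-b_{j_p}t)\big)\tag{14}$$
changes by $o(1)$ between $t=0$ and $t=t_1$.

We evaluate it at $t_1$ with the following result [LSY, Theorem 2.2 and the remark after it].

*Let $U$ be a deterministic Hermitian $N\times N$ matrix with $\|U\|\le N^C$. Suppose its normalized Stieltjes transform satisfies $c\le\operatorname{Im}m_U(x+i\eta)\le C$ for $|x|\le h$ and $g\le\eta\le10$. Here $N^{-1+\sigma}\le g\le N^{-\sigma}$ and $h\le N^{-\sigma}$ for some $\sigma>0$. Let $gN^\sigma\le\tau\le N^{-\sigma}h^2$ and $|x|\le h/2$. Let $m_\tau(z)$ be the unique solution of $m_\tau=m_U(z+\tau m_\tau)$ in the upper half-plane. Then the correlation functions of $U+\sqrt\tau\,\mathrm{GUE}$ at $x$, rescaled by the density $\pi^{-1}\operatorname{Im}m_\tau(x+i0)$, converge vaguely to those of the sine process.*

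Condition on $X$. Take $U=\Lambda_j(X)$, of size $n_jN$, and
$$\tau=n_j\kappa_jt_1,\qquad g=N^{-1+\varepsilon/2},\qquad h=N^{-1/10},\qquad x=b_jt_1.$$
By Lemma 5.1, the hypotheses hold outside an event of probability $O(N^{-D})$ for every $D$. This event is negligible in (14).

By the same lemma, for $\operatorname{Im}z>0$ and $|z|\le N^{-1/2}$, the map $w\mapsto m_U(z+\tau w)$ sends any small fixed disc around $n_j^{-1}\operatorname{tr}M_j$ into itself when $N$ is large. It has a fixed point there, which must be $m_\tau(z)$. So the density at $x$ tends to $\rho_j/n_j$.

Given $X$, the matrices $H_j$ are independent, and their limiting correlation functions do not depend on $X$. Therefore (14) converges to the corresponding moment of the independent processes $\xi_j/\rho_j$. Their linear statistics have exponential moments, so these moments determine the joint law. This proves Theorem 4.1 ii). ∎
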